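\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\cV{\mathcal{V}}
\newcommand\cK{\mathcal{K}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\tN{\widetilde N}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Mass-critical 4NLS in all dimensions]{The mass-critical fourth-order Schr\"odinger equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $L^2$ solutions of the defocusing mass-critical fourth-order Schr\"odinger equation are global and scatter in every dimension $n\ge1$. In the focusing case we obtain the same conclusion, without symmetry, below the mass of the ground state when $n\le8$, and below one third of that mass when $n\ge9$.
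\end{abstract}
\maketitle

\section{Introduction}

Fourth-order dispersion entered the theory of self-focusing laser beams through the work of Karpman and Shagalov \cite{KS}. When it dominates, and when the power is such that scaling preserves the mass $M(u)=\int|u|^2dx$, one is led to
\begin{equation}\label{4NLS}
i\partial_tu+\Delta^2u+\lambda|u|^{\frac8n}u=0,\qquad u:\R\times\R^n\to\mathbb C.
\end{equation}
The sign $\lambda=1$ is defocusing and $\lambda=-1$ is focusing. Throughout, $p=2+\frac8n$. The focusing equation has the nonscattering solution $e^{-it}Q$, where the ground state $Q$ is a nonzero solution of $\Delta^2Q+Q=|Q|^{8/n}Q$ of least mass. One expects scattering for all $L^2$ data if $\lambda=1$, and for all data of mass less than $M(Q)$ if $\lambda=-1$.

Fibich, Ilan and Papanicolaou \cite{FIP} proved global existence in these ranges for $H^2$ data. The closest work to ours is that of Pausader and Shao \cite{PS}, who assume $n\ge5$. They settle the defocusing case and the radial focusing case. For general focusing data they prove scattering below $4^{-n/4}M(Q)$.\footnote{The arXiv version of \cite{PS} prints $4^{-n/8}$. Homogeneity of \eqref{GN} gives $4^{-n/4}$, which is the value quoted in \cite{Kom}. Our thresholds exceed both.} In dimensions $n\le4$, Pausader and Xia \cite{PX} proved scattering in $H^2$ for defocusing mass-supercritical powers, and Dinh \cite{Dinh} obtained global existence for the defocusing equation \eqref{4NLS} somewhat below $H^2$ when $n=4$. For focusing supercritical powers, Komada \cite{Kom} found an analogue of the fractional threshold of \cite{PS}. Inui, Komada and Nishimura \cite{IKN} reached the ground state without symmetry when $n\ge2$ and the critical regularity lies in $[\frac12,2)$.

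Our first result removes the restriction on the dimension. The new cases are $n=1,2,3,4$.

\begin{theorem}\label{ThmA}
Let $n\ge1$ and $\lambda=1$. Every $u_0\in L^2$ is the initial value of a unique solution $u\in C(\R,L^2)\cap L^p(\R\times\R^n)$ of \eqref{4NLS}. One has $\|u\|_{L^p(\R\times\R^n)}\le C(M(u_0))$, and there are $\omega^\pm\in L^2$ with $\|u(t)-e^{it\Delta^2}\omega^\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{theorem}

In the focusing case we reach the optimal threshold up to dimension eight.

\begin{theorem}\label{ThmB}
Let $1\le n\le8$ and $\lambda=-1$. The conclusions of Theorem \ref{ThmA} hold for every $u_0\in L^2$ with $M(u_0)<M(Q)$.
\end{theorem}

In higher dimensions we do not reach $M(Q)$, but we replace the exponentially small fraction in \cite{PS} by one that stays away from zero.

\begin{theorem}\label{ThmC}
Let $n\ge9$ and $\lambda=-1$. The conclusions of Theorem \ref{ThmA} hold for every $u_0\in L^2$ with $M(u_0)<\theta_nM(Q)$, where
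$$\theta_n=\sqrt2\,e^{n/2}\Big(\frac{(n-2)^2(n-4)}{n^2(n-1)}\Big)^{n/4}\Big(1+\frac4n\Big)^{-n^2/8}.$$
This sequence increases from $\theta_9>\frac13$ to the limit $\sqrt2e^{-3/4}>\frac23$.
\end{theorem}

The focusing problem is difficult because \eqref{4NLS} has no Galilean invariance, so the momentum cannot be set to zero. The virial argument then involves, in place of $M(f)\|\Delta f\|_2^2$, the covariance of frequency and group velocity,
$$\cV(f)=\frac12\iint(\xi-\eta)\cdot(|\xi|^2\xi-|\eta|^2\eta)\,|\hat f(\xi)|^2|\hat f(\eta)|^2\,d\xi\,d\eta\ \ge0.$$
Recall the sharp Gagliardo--Nirenberg inequality \cite{FIP,BL}
\begin{equation}\label{GN}
\|f\|_p^p\le C_{GN}M(f)^{\frac4n}\|\Delta f\|_2^2,\qquad C_{GN}=\tfrac{n+4}{n}M(Q)^{-\frac4n}.
\end{equation}
Theorem \ref{ThmB} rests on the fact that this replacement does not change the constant.

\begin{theorem}\label{ThmD}
If $1\le n\le8$ and $f\in H^2$, then $M(f)\|f\|_p^p\le C_{GN}M(f)^{4/n}\,\cV(f)$.
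\end{theorem}

\begin{remark}
This inequality is false in very high dimensions, see Remark \ref{fails}. Whether Theorem \ref{ThmB} holds for $n\ge9$ remains open.
\end{remark}

Let us outline the proofs. We start from the minimal nonscattering solution constructed in \cite{PS}. For $n\ge5$ it is shown there to lie in $H^2$, by a double Duhamel argument that needs this restriction. For $n\le4$ we use instead a long-time Strichartz estimate, a tool introduced by Dodson \cite{Dod1} for the second-order equation. Because the fourth-order propagator gains derivatives, no bilinear or endpoint estimate is needed, even when $n=1$. We do not show that the minimal solution itself is smooth. A virial estimate with a slowly varying scale, in the spirit of \cite{Dod2}, produces $H^2$ solutions in the closure of its orbit whose scattering norm grows linearly. An interaction virial estimate forbids such growth. Interaction functionals go back to \cite{CKSTT} and appear for fourth-order equations in \cite{PS,Kom}; we localize ours as Dodson and Murphy do in \cite{DM}.

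For Theorem \ref{ThmD} we apply \eqref{GN} to $\re(e^{i\theta}f)$ and average in $\theta$. This quantifies the fact that optimizers are real up to a phase (see \cite{LW}), and it compensates for the momentum when the latter is small. Large momentum is handled by classical sharp inequalities. Theorem \ref{ThmC} uses the virial identity orthogonal to the momentum from \cite{PS}, which was applied to focusing problems in \cite{IKN}.

Section \ref{SecNot} collects preliminaries. Section \ref{SecMin} recalls the minimal solutions and proves the long-time estimate. Section \ref{SecReg} is devoted to regularity, Section \ref{SecDef} to Theorem \ref{ThmA}, and Section \ref{SecFoc} to the focusing case.

\section{Notations and some preliminary results}\label{SecNot}

We write $F(u)=\lambda|u|^{8/n}u$ and $\|\cdot\|_q$ for the norm of $L^q(\R^n)$. The letters $K,L,\Lambda$ denote dyadic numbers, and $u_L=P_Lu$, $u_{\le L}$, $u_{>L}$ are the usual smooth Littlewood--Paley pieces. Statements of \cite{PS} are numbered as in the arXiv version. The energy is
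$$E(u)=\frac12\|\Delta u\|_2^2+\frac{\lambda}{p}\|u\|_p^p.$$
We call a mass $M_0<\infty$ \emph{admissible} if $\lambda=1$, or if $\lambda=-1$ and $M_0<M(Q)$. In that case \eqref{GN} gives $E(f)\simeq\|\Delta f\|_2^2$ whenever $M(f)\le M_0$.

We use the following local theory \cite[Proposition 2.1, Lemma 3.3]{PS}. Equation \eqref{4NLS} is locally wellposed in $L^2$ and conserves the mass. A maximal solution with finite $L^p_{t,x}$ norm is global and scatters. Data in $H^2$ of admissible mass give global $H^2$ solutions with conserved energy and momentum. Finally, if a solution has bounded mass and bounded $L^p(J\times\R^n)$ norm, then data close to it in $L^2$ give solutions on $J$ that are close to it in $L^\infty L^2\cap L^p_{t,x}$, uniformly in $J$.

Let $r=\frac{2n}{n-1}$, so that $r=\infty$ if $n=1$. The Strichartz estimates of \cite{KPV,Pau} give $\|e^{it\Delta^2}f\|_{L^p_{t,x}}\lesssim\|f\|_2$ and $\|e^{it\Delta^2}f_{>L}\|_{L^4L^r}\lesssim L^{-1/2}\|f\|_2$. By duality and the Christ--Kiselev lemma \cite{CK}, if $i\partial_tv+\Delta^2v=f_1+f_2$ on an interval containing $t_0$, then
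\begin{multline}\label{Str}
\|v_{>L}\|_{L^\infty L^2}+\|v_{>L}\|_{L^p_{t,x}}+L^{\frac12}\|v_{>L}\|_{L^4L^r}\\
\lesssim\|v_{>L}(t_0)\|_2+\|f_1\|_{L^{p'}_{t,x}}+L^{-\frac12}\|P_{>L}f_2\|_{L^{4/3}L^{r'}}.
\end{multline}

We also need the local conservation laws. Put $\mathbf p=\im(\bar v\nabla v)$ and $\mathbf q_l=\im(\nabla\bar v\cdot\partial_l\nabla v)$. If $i\partial_tv+\Delta^2v+F(v)+\cE=0$, then
\begin{equation}\label{laws}
\begin{split}
\partial_t|v|^2&=\dv(4\mathbf q-2\Delta\mathbf p)-2\im(\bar v\cE),\\
\partial_t\mathbf p_j&=\partial_l\mathbf T_{jl}+\partial_j\re(\bar v\cE)-2\re(\bar\cE\partial_jv),
\end{split}
\end{equation}
where repeated indices are summed and
$$\mathbf T_{jl}=4\re(\partial_j\nabla v\cdot\partial_l\nabla\bar v)+\tfrac{4\lambda}{n+4}\delta_{jl}|v|^p-\partial_{jl}|\nabla v|^2-2\Delta\re(\partial_jv\partial_l\bar v)+\tfrac12\partial_{jl}\Delta|v|^2.$$
To check the quadratic terms, write them on the Fourier side. With $\mu=\frac12(\xi+\eta)$ and $\kappa=\xi-\eta$ one has $|\xi|^4-|\eta|^4=\kappa\cdot\mu\,(4\xi\cdot\eta+2|\kappa|^2)$ and $\mu_j\mu_l=\frac12(\xi_j\eta_l+\xi_l\eta_j)+\frac14\kappa_j\kappa_l$.

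Testing \eqref{GN} on a Gaussian gives
\begin{equation}\label{Gauss}
C_{GN}\ge C_G:=\frac{4}{\pi^2n(n+2)}\Big(1+\frac4n\Big)^{-n/2}.
\end{equation}
With $\tau=\Gamma(n/2)/\Gamma(n)$, the sharp Sobolev inequalities \cite{Lieb} read
\begin{align*}
S_1\|f\|_{\frac{2n}{n-2}}^2&\le\|\nabla f\|_2^2,& S_1&=\pi n(n-2)\tau^{2/n}&&(n\ge3),\\
S_2\|f\|_{\frac{2n}{n-4}}^2&\le\|\Delta f\|_2^2,& S_2&=\pi^2(n+2)n(n-2)(n-4)\tau^{4/n}&&(n\ge5).
\end{align*}

\section{Minimal-mass solutions and a long-time Strichartz estimate}\label{SecMin}

\subsection{The three scenarios}
Let $M_{max}>0$ be the supremum of the numbers $M_0$ such that solutions of mass less than $M_0$ obey a uniform $L^p_{t,x}$ bound. Our theorems are lower bounds for $M_{max}$.

\begin{theorem}[{\cite[Theorem 3.1, Corollary 3.2, Lemma 3.6]{PS}}]\label{min}
Let $n\ge1$ and $M_{max}<\infty$. There are a solution $u$ of mass $M_{max}$ on an interval $I$, and smooth functions $N:I\to(0,\infty)$ and $y:I\to\R^n$, such that
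$$\big\{N(t)^{-n/2}u\big(t,y(t)+\cdot/N(t)\big):t\in I\big\}$$
is precompact in $L^2$, and
\begin{equation}\label{param}
|\dot N|\lesssim N^5,\quad|\dot y|\lesssim N^3,\quad
\|u\|_{L^p(J\times\R^n)}^p\simeq\int_JN^4dt\ \text{ if }\int_JN^4dt\ge1.
\end{equation}
Moreover, either $I=(0,\infty)$ and $N(t)=t^{-1/4}$ (self-similar solution), or $I=\R$, $N\le1$ and $\liminf_{t\to\pm\infty}N(t)=0$ (cascade), or $I=\R$ and $N\equiv1$ (soliton).
\end{theorem}

\begin{proposition}[{\cite[Propositions 5.1--5.4]{PS}}]\label{high}
If $n\ge5$ and $M_{max}$ is admissible, then $u$ is a soliton and is bounded in $H^2$. For every unit vector $\mathbf e$ orthogonal to its momentum,
\begin{equation}\label{orth}
\lim_{T\to\infty}\frac1T\int_0^T\Big(\|\partial_{\mathbf e}\nabla u\|_2^2+\frac{\lambda}{n+4}\|u\|_p^p\Big)dt=0.
\end{equation}
\end{proposition}

Until the end of Section \ref{SecReg} we assume that $n\le4$, so that $p\ge4$, and that $M_{max}$ is admissible. We let $u$ be as in Theorem \ref{min}, and implicit constants may depend on $u$. In all three scenarios, after a time translation, $u$ is defined on $[0,\infty)$ and $N\le1$ there. Also $\int_0^\infty N^4dt=\infty$, because $N^{-4}$ is Lipschitz. By \eqref{param}, $N$ varies by a bounded factor on any interval where $\int N^4dt\le1$.

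\subsection{The long-time estimate}
For an interval $J\subset[0,\infty)$, let $X_J(L)$ be the left side of \eqref{Str} on $J$ with $v=u$. Put $\cK_J=\int_JN^5dt$ and
$$H_J(L)=\int_J\big(\|u_{>L}\|_p^p+L^2\|u_{>L}\|_r^4\big)dt,\qquad B_J(L)=\sum_{K\le L}\Big(\frac KL\Big)^{\frac32}H_J(K).$$
These two quantities are additive in $J$. If $\int_JN^4dt\le1$, then \eqref{Str} with $f_2=0$ gives $X_J(L)\lesssim1$. Hence for all $J$ and $L$,
\begin{equation}\label{triv}
H_J(L)\lesssim1+\int_JN^4dt.
\end{equation}
We also set, with norms taken over $J$,
$$W_J(L)=L^{-1}\|u_{\le L}\|_{L^{16/n}L^8}^{8/n},\qquad Y_J(L)=\sum_{K\le L}\Big(\frac KL\Big)^{\frac32}K^{\frac12}\|u_{>K}\|_{L^4L^r}.$$

\begin{lemma}\label{nonlin}
One can write $F(u)-F(u_{\le L})=G_1+G_2$ with
$$\|G_1\|_{L^{p'}_{t,x}}\lesssim\|u_{>L}\|_{L^p_{t,x}}^{p-1},\qquad
\|G_2\|_{L^{4/3}L^{r'}}+\|P_{>L}F(u_{\le L})\|_{L^{4/3}L^{r'}}\lesssim L^{\frac12}W_J(L)Y_J(L).$$
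Moreover $W_J(L)\lesssim B_J(L)^{1/2}$ and $Y_J(L)\lesssim B_J(L)^{1/4}$.
\end{lemma}

\begin{proof}
Let $v=u_{\le L}$. Split the difference so that $|G_1|\lesssim|u_{>L}|^{p-1}$ and $|G_2|\lesssim|v|^{8/n}|u_{>L}|$. Their bounds follow from H\"older's inequality, since $\frac1{r'}=\frac1n+\frac1r$. Next,
$$|\Delta F(v)|\lesssim|v|^{\frac8n}|\Delta v|+|v|^{\frac8n-1}|\nabla v|^2,$$
and $\|\nabla v\|_q^2\lesssim\|v\|_8\|\nabla^2v\|_r$ for $\frac2q=\frac18+\frac1r$. Since $u_K=u_{>K/2}-u_{>K}$, Bernstein's inequality gives
$$\|P_{>L}F(v)\|_{r'}\lesssim L^{-2}\|v\|_8^{8/n}\|\nabla^2v\|_r\lesssim L^{-2}\|v\|_8^{8/n}\sum_{K\le L}K^2\|u_{>K}\|_r.$$
Integration in time proves the first assertion. The bound for $Y_J$ is H\"older's inequality for the sum. Finally $\|u_K\|_8\lesssim K^{n/4}\|u_K\|_{8/3}\lesssim K^{n/4}\|u_K\|_r^{n/4}$, by interpolation with the mass. Thus
\begin{equation}\label{L8}
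\|u_K\|_{L^{16/n}L^8}\lesssim K^{\frac n8}\big(K^{\frac12}\|u_K\|_{L^4L^r}\big)^{\frac n4}.
\end{equation}
For $K\le L$ this is $O(K^{n/8}(L/K)^{3n/32}B_J(L)^{n/16})$. Summing in $K$ gives the bound for $W_J$.
\end{proof}

By \eqref{Str} and Lemma \ref{nonlin}, for every $t_0\in J$,
\begin{equation}\label{basic}
X_J(L)\lesssim\|u_{>L}(t_0)\|_2+\|u_{>L}\|_{L^p(J\times\R^n)}^{p-1}+W_J(L)Y_J(L).
\end{equation}

\begin{proposition}\label{long}
For every interval $J\subset[0,\infty)$ and every $L$,
\begin{equation}\label{LTS}
H_J(L)\le B_J(L)\lesssim1+\cK_JL^{-5/4}.
\end{equation}
If $\cK_J<\infty$, then $B_J(L)\to0$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Let $0<\eta<1$. By compactness there is $C(\eta)$ such that $\|u_{>L}(t)\|_2^4\le\eta^3$ whenever $L\ge C(\eta)N(t)$. Suppose that this holds on an interval $J'$ and that $B_{J'}(L)\le\eta$. Since $\frac{p-1}p\ge\frac34$, \eqref{basic} gives $X_{J'}(L)\lesssim\eta^{3/4}$, and so $H_{J'}(L)\lesssim\eta^3$.

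Let $J$ be compact. Cut it into intervals on which $\int N^4dt=1$, except for a last one on which $\int N^4dt\le1$. Call such an interval bad if $C(\eta)N>L$ at one of its points. On a bad interval, $N^4\lesssim_\eta L^{-5/4}N^{21/4}\le L^{-5/4}N^5$. The number $\nu$ of bad intervals is therefore at most $1+C_\eta\cK_JL^{-5/4}$. Each contributes $O(1)$ to $H_J(L)$, by \eqref{triv}. The rest of $J$ splits into at most $\nu+1+B_J(L)/\eta$ intervals $J'$ as above. Hence
\begin{equation}\label{rec}
H_J(L)\le C\big(\nu+\eta^3+\eta^2B_J(L)\big),
\end{equation}
with $C$ independent of $\eta$.

The number $Z=\sup_LH_J(L)/(1+\cK_JL^{-5/4})$ is finite by \eqref{triv}. As $\frac54<\frac32$, we have $B_J(L)\lesssim Z(1+\cK_JL^{-5/4})$. So \eqref{rec} gives $Z\le C_\eta+C\eta^2Z$, and a fixed small $\eta$ yields \eqref{LTS}. Noncompact $J$ follow by monotone convergence.

If $\cK_J<\infty$ and $L\ge\max(1,C(\eta))$, there is no bad interval, and \eqref{rec} gives $H_J(L)\lesssim\eta^2(1+\cK_J)$. Thus $H_J(L)\to0$, and then $B_J(L)\to0$ by dominated convergence.
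\end{proof}

\section{Gaining regularity in low dimensions}\label{SecReg}

\subsection{The case of a rapid cascade}
The next result covers, in particular, the self-similar solution.

\begin{proposition}\label{cascade}
One has $\int_0^\infty N^5dt=\infty$.
\end{proposition}

\begin{proof}
Suppose not. Take $J=[0,\infty)$ and omit it from the notation. Since $N^5$ is integrable and Lipschitz, $N(t)\to0$. By compactness, $\|u_{>L}(t)\|_2\to0$ as $t\to\infty$ for each $L$. Proposition \ref{long} gives $X(L)\lesssim1+L^{-5/16}$, and it shows that $\|u_{>L}\|_{L^p_{t,x}}$ and $W(L)$ tend to zero as $L\to\infty$. Let $t_0\to\infty$ in \eqref{basic} and absorb the second term. For $L\ge L_0$ we get
\begin{equation}\label{boot}
X(L)\le CW(L)\sum_{K\le L}(K/L)^{3/2}X(K).
\end{equation}
If $L_0$ is large enough, this implies $L^{5/4}X(L)\le\frac12\sup_{K\le L}K^{5/4}X(K)$ for $L\ge L_0$, and the supremum is finite. By induction, $X(L)\lesssim L^{-5/4}$.

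Now the right side of \eqref{L8} is $O(\min(K^{3n/64},K^{-3n/16}))$, which is summable. Hence $W(L)\lesssim L^{-1}$, and \eqref{boot} improves the bound to $X(L)\lesssim L^{-9/4}$ for large $L$. So $u$ is bounded in $H^{17/8}$. By interpolation $\|\Delta u(t)\|_2\lesssim L^2+\|u_{>L}(t)\|_2^{1/17}$ for every $L$, and therefore $\|\Delta u(t)\|_2\to0$. Conservation of energy gives $E(u)=0$, so $u=0$. This is a contradiction.
\end{proof}

\subsection{A slowly varying scale}
Let $s(t)=\int_0^tN^4dt'$. We regard $N$ also as a function of $s\in[0,\infty)$ and denote $d/ds$ by a prime. Then $|(\log N)'|\le C_*$ by \eqref{param}. The following lemma is a form of the smoothing procedure of \cite{Dod2}.

\begin{lemma}\label{open}
For each $\ell\ge1$ there is a function $\tN$ such that $e^{-C_*\ell}N\le\tN\le N$, $|(\log\tN)'|\le C_*$, $\tN'=0$ wherever $\tN<N$, and
\begin{equation}\label{TV}
\int_0^{s_1}|\tN'|\,ds\le\frac2\ell\int_0^{s_1}\tN\,ds+2\qquad\text{for all }s_1>0.
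\end{equation}
\end{lemma}

\begin{proof}
Extend $N$ by a constant to $s<0$, and put
$$\tN(s)=\max_{0\le a\le\ell}\ \min_{0\le b\le\ell}N(s-a+b).$$
The first two properties are immediate. For each $\nu>0$, the set $\{\tN>\nu\}$ is the union of those components of $\{N>\nu\}$ that are longer than $\ell$. If $\tN(s)<N(s)$, then for all $\nu$ below a level strictly larger than $\tN(s)$, a fixed neighborhood of $s$ lies in a single component of $\{N>\nu\}$. Hence $\tN$ is constant near $s$. Finally, $\{\tN>\nu\}$ has at most $2+\frac2\ell|\{\tN>\nu\}\cap(0,s_1)|$ boundary points in $(0,s_1)$. Integrating over $0<\nu<1$ gives \eqref{TV}, by the coarea formula.
\end{proof}

\subsection{A local bound on two derivatives}
The point of the next proposition is that $C_1$ does not depend on the radius $R$.

\begin{proposition}\label{local}
There is $C_1$ with the following property. For every integer $S\ge1$ and every $R\ge8S$ there are an interval $J$ with $\int_JN^4dt=S$ and a number $\Lambda\ge R$ such that
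$$\int_J\int_{|x-y(t)|\le R/N(t)}|\nabla^2u_{\le\Lambda}|^2\,dx\,dt\le C_1S.$$
\end{proposition}

\begin{proof}
Take $\tN$ from Lemma \ref{open} with $\ell=R^2$. Let $T$ be large, with $s(T)$ a multiple of $S$. Put $\cK=\cK_{[0,T]}$, choose $\Lambda\simeq\cK^{4/5}$, and let $v=u_{\le\Lambda}$. By Proposition \ref{cascade}, $\Lambda\to\infty$ as $T\to\infty$. Implicit constants below are independent of $R$, $S$ and $T$.

\emph{The truncation error.} The function $v$ satisfies \eqref{laws} with $\cE=P_{\le\Lambda}F(u)-F(v)$. By \eqref{LTS}, $B_{[0,T]}(\Lambda)\lesssim1$. Lemma \ref{nonlin} then shows that $\cE$ is the sum of a term of size $O(1)$ in $L^{p'}_{t,x}$ and a term of size $O(\Lambda^{1/2})$ in $L^{4/3}L^{r'}$. Summing the bounds $H_{[0,T]}(K)\lesssim(\Lambda/K)^{3/2}$ over $K\le\Lambda$, we get
$$\|\nabla v\|_{L^p_{t,x}}\lesssim\Lambda,\qquad\|\nabla v\|_{L^4L^r}\lesssim\Lambda^{1/2}.$$
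The same bounds hold with $N(t)v$ in place of $\nabla v$. Indeed, splitting $v$ at frequency $N(t)$ gives $N\|v\|_p\lesssim\|\nabla v\|_p+N^{1+4/p}$ and $N\|v\|_r\lesssim\|\nabla v\|_r+N^{3/2}$, and the extra terms contribute at most $\cK^{1/p}\lesssim\Lambda$ and $\cK^{1/4}\lesssim\Lambda^{1/2}$. Therefore
\begin{equation}\label{err}
\int_0^T\!\!\int(|\nabla v|+N|v|)\,|\cE|\,dx\,dt\lesssim\Lambda.
\end{equation}

\emph{The virial estimate.} Set $z=\tN(t)(x-y(t))/R$, $a(z)=\langle z\rangle=(1+|z|^2)^{1/2}$ and $b=R(\nabla a)(z)$. Define
$$A(t)=-\int b\cdot\mathbf p\,dx,\qquad D(t)=\int\langle z\rangle^{-3}|\nabla^2v|^2dx.$$
Clearly $|A|\lesssim R\Lambda$. An integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{interp}
\int\langle z\rangle^{-3/2}|\nabla v|^2dx\lesssim D^{1/2}+N^2.
\end{equation}
By \eqref{laws},
$$\dot A=\int\partial_lb_j\,\mathbf T_{jl}-\int\partial_tb\cdot\mathbf p+O\Big(\int(R|\nabla v|+N|v|)|\cE|\Big).$$
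We have $\nabla b=\tN(\nabla^2a)(z)\ge\tN\langle z\rangle^{-3}\mathrm{Id}$, as well as $|\nabla b|\lesssim\tN$, $|\nabla^3b|\lesssim\tN N^2\langle z\rangle^{-3}$ and $|\nabla^5b|\lesssim\tN N^4$. Moving the derivatives in the last three terms of $\mathbf T$ onto $b$ and using \eqref{interp}, we find
$$\int\partial_lb_j\,\mathbf T_{jl}\ge4\tN D-C\tN\big(N^2D^{1/2}+N^4+\|u\|_p^p\big).$$
Let $\vartheta=R|\tN'|/\tN$, so that $\vartheta\lesssim R$ and $\vartheta=0$ unless $\tN=N$. We have
$$\partial_tb=(\nabla^2a)(z)\big(-\tN\dot y+RN^4(\tN'/\tN)z\big),$$
and $|\nabla^2a|+|(\nabla^2a)z|\lesssim\langle z\rangle^{-1}$. Hence \eqref{param} and \eqref{interp} give
$$\Big|\int\partial_tb\cdot\mathbf p\Big|\lesssim\tN N^3(1+\vartheta)(D^{1/4}+N).$$
We apply Young's inequality, integrate in time and use \eqref{err}:
$$\int_0^T\tN D\,dt\lesssim\int_0^T\tN\big(N^4+N^4\vartheta^{4/3}+\|u\|_p^p\big)dt+R\Lambda.$$

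Put $\mathcal M=\int_0^{s(T)}\tN ds=\int_0^T\tN N^4dt$. The term with $\|u\|_p^p$ is $O(\mathcal M)$ by \eqref{param}, since $\tN$ varies by a bounded factor on unit intervals in $s$. The term with $\vartheta$ is $O(R^{4/3}\int|\tN'|ds)$, which is $O(\mathcal M+R^{4/3})$ by \eqref{TV}. Finally $\mathcal M\ge e^{-C_*\ell}\cK$, while $\Lambda\simeq\cK^{4/5}$. So for $T$ large, depending on $R$,
\begin{equation}\label{avg}
\int_0^T\tN D\,dt\lesssim\mathcal M,\qquad\mathcal M\ge8S,\qquad\Lambda\ge R.
\end{equation}

\emph{Choice of the interval.} Cut $[0,T]$ into intervals $J_i$ with $\int_{J_i}N^4dt=S$, and let $\nu_i=\min_{J_i}\tN$. By \eqref{TV},
$$\mathcal M\le S\sum_i\nu_i+S\int_0^{s(T)}|\tN'|ds\le S\sum_i\nu_i+\frac{\mathcal M}2.$$
With \eqref{avg} this gives $\sum_i\nu_i\int_{J_i}D\,dt\lesssim S\sum_i\nu_i$. Thus $\int_{J_i}D\,dt\lesssim S$ for some $i$. Since $|z|\le1$ when $|x-y(t)|\le R/N(t)$, the proposition follows.
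\end{proof}

\begin{proposition}\label{smooth}
There is $C_2$ such that for every integer $S\ge1$ there are a time $T>0$ and a global $H^2$ solution $w$ of mass $M_{max}$ with
$$\|w\|_{L^p([0,T]\times\R^n)}^p\ge S/C_2,\qquad TE(w)\le C_2S.$$
\end{proposition}

\begin{proof}
Fix $S$. Apply Proposition \ref{local} with $R=j\to\infty$, and let $J_j$ be the resulting interval and $t_j$ its left endpoint. With $N_j=N(t_j)$, put
$$w_j(t,x)=N_j^{-n/2}u\big(t_j+N_j^{-4}t,\ y(t_j)+N_j^{-1}x\big),\qquad0\le t\le T_j=N_j^4|J_j|.$$
By \eqref{param}, $N\simeq_SN_j$ and $|y-y(t_j)|\lesssim_SN_j^{-1}$ on $J_j$. Hence $T_j\simeq_S1$, and there are $R_j,\Lambda_j\to\infty$ with
$$\int_0^{T_j}\!\!\int_{|x|\le R_j}|\nabla^2P_{\le\Lambda_j}w_j|^2dx\,dt\le C_1S,\qquad\|w_j\|_{L^p([0,T_j]\times\R^n)}^p\simeq S.$$
Along a subsequence, $T_j\to T>0$ and $w_j(0)$ converges in $L^2$. Let $w$ be the solution with the limiting data. By stability, $w$ exists on $[0,T_j]$ for large $j$, and the norm of $w-w_j$ in $L^\infty L^2\cap L^p_{t,x}$ on that interval tends to zero. Weak lower semicontinuity gives $\int_0^T\|\Delta w\|_2^2dt\le C_1S$. In particular $w(t)\in H^2$ for some $t$, so $w$ is a global $H^2$ solution. Both inequalities follow, the second because $E(w)\simeq\|\Delta w(t)\|_2^2$ for all $t$.
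\end{proof}

\section{Proof of Theorem \ref{ThmA}}\label{SecDef}

\subsection{An interaction virial estimate}
The following estimate applies to all $H^2$ solutions and uses no compactness.

\begin{proposition}\label{inter}
Let $n\le8$ and let $M_0>0$ be admissible. Suppose that for some $c>0$,
\begin{equation}\label{coer}
\cV(f)+\frac{\lambda n}{n+4}M(f)\|f\|_p^p\ge cM(f)\|f\|_p^p\quad\text{whenever }f\in H^2,\ M(f)\le M_0.
\end{equation}
Then for every $\eps>0$ there is $C_\eps$ such that all $H^2$ solutions $w$ of mass $M_0$ satisfy
$$\|w\|_{L^p([0,T]\times\R^n)}^p\le\eps\,TE(w)+C_\eps\qquad\text{for all }T>0.$$
\end{proposition}

\begin{proof}
The claim is scale invariant, so assume $E(w)=1$. Then $\|w(t)\|_{H^2}\lesssim1$. Let $0<\delta<1$, and let $\chi$ be a smooth radial function with $\mathbf 1_{B(0,1)}\le\chi\le\mathbf 1_{B(0,1+\delta)}$. For large $R$ put
$$\psi(x)=\frac1{\log R}\int_R^{R^2}(\chi^2*\chi^2)\Big(\frac x\rho\Big)\frac{d\rho}\rho,\qquad
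I(t)=-\iint\psi(x-y)\,(x-y)\cdot\mathbf p(x)\,|w(y)|^2dx\,dy.$$
Then $|I|\lesssim R^2$, $|x||\nabla\psi|\lesssim_\delta1/\log R$, and $|\nabla^j(x\psi)|\lesssim_\delta R^{1-j}$ for $2\le j\le5$.

We differentiate $I$ by means of \eqref{laws}. To justify this, apply \eqref{laws} to $w_{\le\Lambda}$ and let $\Lambda\to\infty$. The error $\cE$ tends to zero in $L^2$, locally uniformly in time, because $H^2\subset L^{2p-2}$ for $n\le8$. The terms in which a derivative falls on $\psi$ are $O_\delta(1/\log R)$. Up to such an error,
$$\dot I=4\iint\psi(x-y)\Big[\Big(|\nabla^2w|^2+\frac{\lambda n}{n+4}|w|^p\Big)(x)\,|w(y)|^2-\mathbf p(x)\cdot\mathbf q(y)\Big]dx\,dy.$$

Let $\chi_z=\chi((\cdot-z)/\rho)$ and $w_z=\chi_zw$. Then
$$(\chi^2*\chi^2)\Big(\frac{x-y}\rho\Big)=\rho^{-n}\int\chi_z^2(x)\chi_z^2(y)\,dz.$$
Commuting $\chi_z$ with the derivatives costs $O_\delta(1/R)$ after integration in $z$. Replacing $\chi_z^2|w|^p$ by $|w_z|^p$ costs $O(\|\chi^2-\chi^p\|_1)=O(\delta)$. By Plancherel's theorem, the function $M(f)\|\nabla^2f\|_2^2-\int\mathbf p\cdot\int\mathbf q$ of $f\in H^2$ equals $\cV(f)$. Hence
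$$\dot I=\frac4{\log R}\int_R^{R^2}\!\!\int\Big[\cV(w_z)+\frac{\lambda n}{n+4}M(w_z)\|w_z\|_p^p\Big]\frac{dz}{\rho^n}\frac{d\rho}\rho+O(\delta)+O_\delta\Big(\frac1{\log R}\Big).$$
By \eqref{coer}, the main term is at least a constant, independent of $\delta$ and $R$, times
$$P(t)=\iint_{|x-y|\le\sqrt n}|w(x)|^p|w(y)|^2dx\,dy.$$

Tile $\R^n$ by unit cubes $\square$, on which $\|w\|_{L^p(\square)}^p\lesssim\|w\|_{L^2(\square)}^{8/n}\|w\|_{H^2(\square)}^2$. Separating the cubes of mass at most $\eta$ from the others gives $\|w\|_p^p\lesssim\eta^{4/n}+P/\eta$. Therefore
$$\int_0^T\|w\|_p^p\,dt\lesssim\eta^{4/n}T+\eta^{-1}\Big(R^2+\delta T+\frac{C_\delta T}{\log R}\Big).$$
It remains to choose $\eta$, then $\delta$, then $R$.
\end{proof}

\subsection{Exclusion of the minimal solution}

\begin{proposition}\label{rigid}
Let $n\le8$. It is impossible that $M_{max}$ is admissible and \eqref{coer} holds with $M_0=M_{max}$.
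\end{proposition}

\begin{proof}
Suppose both hold. If $n\le4$, Propositions \ref{smooth} and \ref{inter} give $S/C_2\le\eps C_2S+C_\eps$ for all integers $S$. This is absurd when $\eps<C_2^{-2}$. If $5\le n\le8$, the soliton of Proposition \ref{high} is an $H^2$ solution with $\|u\|_{L^p([0,T]\times\R^n)}^p\gtrsim T$ for $T\ge1$. This contradicts Proposition \ref{inter}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
If $\lambda=1$, every finite mass is admissible, and \eqref{coer} holds because $\cV\ge0$. So $M_{max}=\infty$ for $n\le8$, by Proposition \ref{rigid}. For $n\ge5$ the same conclusion is the theorem of \cite{PS}, and follows from \eqref{orth} and \eqref{param}.
\end{proof}

\section{The focusing case}\label{SecFoc}

We first prove Theorem \ref{ThmD}. By homogeneity and scaling, assume that $|\hat f|^2d\xi$ is a probability measure whose covariance matrix $\Sigma$ has trace $1$. We write $\langle\cdot\rangle$ for its expectation. With $\Theta=\|f\|_p^p/C_{GN}$, we must show that $\Theta\le\cV(f)$.

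\subsection{The moments of the frequency}
Let $b\in\R^n$ minimize $\langle|\xi-b|^4\rangle$. Put $\zeta=\xi-b$ and $Y=|\zeta|^2$, so that $\langle Y\zeta\rangle=0$. After a rotation, $\mu=\langle\zeta\rangle=\sqrt\beta\,\mathbf e_1$ with $\beta\ge0$. We set
$$\alpha=\Sigma_{11}\in(0,1],\qquad q=\langle Y\rangle=1+\beta,\qquad m=\sigma^2=\langle Y^2\rangle\quad(\sigma>q).$$
Note that $\langle\zeta_1^2\rangle=\alpha+\beta$. Applying \eqref{GN} to $e^{-ib\cdot x}f$ gives $\Theta\le m$. Put also
$$G=\mathrm{Id}+2\Sigma,\qquad\kappa=\beta(\Sigma^{-1})_{11}\ge\beta/\alpha\ge\beta,\qquad\cL=1+2\alpha+6\beta+9\beta^2(G^{-1})_{11}.$$

\begin{lemma}\label{mom}
One has $m\ge q^2(1+\kappa)$ and
\begin{gather}
\cL\le1+2\alpha+6\beta+9\beta^2,\qquad\cL\le3q+3\beta(1+\kappa),\label{Lb}\\
\cV(f)\ge m-\tfrac14\beta\cL\ge\frac mq\Big(1+\frac\beta4\Big).\label{Vb}
\end{gather}
\end{lemma}

\begin{proof}
The covariance of $Y$ and $\zeta$ is $-q\mu$. By the Cauchy--Schwarz inequality, $m-q^2\ge q^2\mu\cdot\Sigma^{-1}\mu=q^2\kappa$. The bounds \eqref{Lb} follow from $G\ge\mathrm{Id}$ and $G\ge3\Sigma$. Expanding $\cV(f)=\langle|\zeta+b|^2(\zeta+b)\cdot(\zeta-\mu)\rangle$ and using $\langle Y\zeta\rangle=0$, we get
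$$\cV(f)=m-b\cdot(G+3\beta)\mu+b\cdot Gb.$$
Completing the square in $b$ gives the first inequality in \eqref{Vb}. The second holds because $\cL\le3q(1+\kappa)\le3m/q$.
\end{proof}

\subsection{Averaging over the phase}
Let $k=4/n$ and $g(R)=\frac1{2\pi}\int_0^{2\pi}(1+R\cos\theta)^{1+k}d\theta$ for $0\le R\le1$. We claim that
\begin{equation}\label{g}
g(R)/g(1)\le1-c_n(1-R^2),
\end{equation}
where $c_n=1-1/g(1)$ for $n\ne3$ and $c_3=\frac{14}{33}$. Indeed,
$$g(R)=\sum_{j\ge0}\binom{1+k}{2j}\binom{2j}j4^{-j}R^{2j}.$$
If $n\ne3$, all coefficients are nonnegative. Then $g$ is convex in $R^2$ and lies below its chord. If $n=3$, the coefficients with $j\ge2$ are negative. Then $g$ is concave in $R^2$ and lies below its tangent at $R=1$, where $\frac{g'(1)}{2g(1)}=\frac{k(k+1)}{2(2k+1)}=\frac{14}{33}$.

Put $\delta_n=16c_n/(n+4)$. We have $g(1)=\frac{63}8,\frac52,\frac32$ for $n=1,2,4$. For $n=5,6,7$ we use $g(1)\ge1+\frac{k(k+1)}4$, and for $n=8$ we use $g(1)=\frac{8\sqrt2}{3\pi}>\frac65$. This gives
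\begin{equation}\label{delta}
(\delta_1,\dots,\delta_4)=\big(\tfrac{176}{63},\tfrac85,\tfrac{32}{33},\tfrac23\big),\qquad
\delta_n^{-1}\le\tfrac{17}8,\tfrac{23}8,\tfrac{15}4,\tfrac92\ \text{ for }n=5,6,7,8.
\end{equation}

\begin{lemma}\label{phase}
For every $c\ge\sqrt{km}$,
$$\Theta\le m-\frac{\delta_n}4\,\beta m\Big(\frac1{\alpha+\beta}+\frac{2c}{m-2cq+c^2}\Big).$$
\end{lemma}

\begin{proof}
Let $w=e^{-ib\cdot x}f$ and $A(\zeta)=|\zeta|^4+km$, so that $\langle A\rangle=(1+k)m$. By \eqref{GN} and the weighted arithmetic--geometric mean inequality, every $h\in H^2$ satisfies
$$\|h\|_p^p\le C_{GN}\,m\Big(\frac1{\langle A\rangle}\int A|\hat h|^2d\zeta\Big)^{1+k}.$$
Take $h=\sqrt2\re(e^{i\theta}w)$. The quantity in parentheses is then $1+R\cos(2\theta-\theta_0)$ for some $\theta_0$, with
$$R=\frac1{\langle A\rangle}\Big|\int A(\zeta)\hat w(\zeta)\hat w(-\zeta)\,d\zeta\Big|\le1.$$
The average of $|h|^p$ in $\theta$ is $g(1)|w|^p$. Hence, by \eqref{g},
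\begin{equation}\label{gain}
\Theta\le m\,g(R)/g(1)\le m-c_nm(1-R^2).
\end{equation}

We now bound $1-R^2$ from below. Let $\rho_\pm(\zeta)=|\hat w(\pm\zeta)|^2$. By the Cauchy--Schwarz inequality,
$$R^2\langle A\rangle\le\int A\,\frac{2\rho_+\rho_-}{\rho_++\rho_-}=\langle A\rangle-\int A\,\frac{(\rho_+-\rho_-)^2}{2(\rho_++\rho_-)}.$$
If $\varphi$ is real and odd in $\zeta$, then $\langle\varphi\rangle=\frac12\int\varphi(\rho_+-\rho_-)$, and the same inequality gives
$$\langle\varphi\rangle^2\le(1-R^2)\langle A\rangle\langle\varphi^2/A\rangle.$$
Choose $\varphi=(c-Y)\zeta_1$, for which $\langle\varphi\rangle^2=c^2\beta$. Since $c^2\ge km$, we have $A\ge\frac{km}{c^2}((Y-c)^2+2c\zeta_1^2)$. The harmonic mean is concave, so
$$\Big\langle\frac{\varphi^2}A\Big\rangle\le\frac{c^2}{km}\Big\langle\Big(\frac1{\zeta_1^2}+\frac{2c}{(Y-c)^2}\Big)^{-1}\Big\rangle\le\frac{c^2}{km}\Big(\frac1{\alpha+\beta}+\frac{2c}{m-2cq+c^2}\Big)^{-1}.$$
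We insert the resulting bound for $1-R^2$ in \eqref{gain} and note that $\frac{c_nk}{1+k}=\frac{\delta_n}4$.
\end{proof}

\subsection{The sharp inequality}

\begin{proof}[Proof of Theorem \ref{ThmD}]
Suppose that $\Theta>\cV(f)$. By \eqref{Vb} and Lemma \ref{phase}, we have $\beta>0$ and
\begin{equation}\label{near}
\cL>\delta_nm\Big(\frac1{\alpha+\beta}+\frac{2c}{m-2cq+c^2}\Big)\qquad\text{for all }c\ge\sqrt{km}.
\end{equation}
We contradict this by means of a second upper bound for $\Theta$. The function $f_0=e^{-i\langle\xi\rangle\cdot x}f$ has the same modulus as $f$, and $\|f_0\|_2=\|\nabla f_0\|_2=1$.

\textbf{Case $n\le4$.} We bound $\|f\|_p^p$ by applying classical inequalities to $f_0$.
\begin{itemize}
\item If $n=1$, then $\|f\|_\infty\le1$, and $\|h\|_6^6\le\frac4{\pi^2}\|h\|_2^4\|h'\|_2^2$ by \cite{Nagy}. So $\|f\|_{10}^{10}\le4/\pi^2$.
\item If $n=2$, then $\|h\|_6^6\le\frac1\pi\|\nabla h\|_2^2\|h\|_4^4$ by \cite{DD}, and $\|f\|_4^4\le\|f\|_6^3$. So $\|f\|_6^6\le1/\pi^2$.
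\item If $n=3,4$, then $\|f\|_p^p\le\|f\|_{2n/(n-2)}^4\le S_1^{-2}$.
\end{itemize}
Dividing by $C_G$ from \eqref{Gauss}, we get $\Theta\le\Gamma_n$, where
$$\Gamma_1=3\sqrt5,\qquad\Gamma_2=6,\qquad\Gamma_3=\tfrac53(\tfrac2\pi)^{2/3}(\tfrac73)^{3/2}<4.4,\qquad\Gamma_4=\tfrac94.$$
By Lemma \ref{mom}, $q(1+\kappa)(1+\beta/4)\le\Gamma_n$. Since $(1+\beta)^2(4+\beta)\ge18\beta$, \eqref{Lb} yields
$$\frac\cL q\le3+\frac{3\beta\,\Gamma_n}{q^2(1+\beta/4)}\le3+\frac23\Gamma_n.$$
On the other hand, take $c=\sqrt{km}$ in \eqref{near} and use $\alpha+\beta\le q$. With $z=q/\sigma$ and $a=2\sqrt k/(1+k)\le1$, we get
$$\frac\cL q>\frac{\delta_n}{z^2(1-az)}\ge\frac{27a^2}4\,\delta_n=\frac{108\,n\,\delta_n}{(n+4)^2}.$$
For $n=1,2,3,4$ the right side is at least $12$, $9.6$, $6.4$, $4.5$, whereas $3+\frac23\Gamma_n$ is at most $7.5$, $7$, $6$, $4.5$. This is a contradiction.

\textbf{Case $5\le n\le8$.} H\"older's inequality gives
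$$\|f\|_p^p\le\|f\|_{\frac{2n}{n-2}}^{16/n}\|f\|_{\frac{2n}{n-4}}^{2-8/n}.$$
The Sobolev inequality for $e^{-ib\cdot x}f$ gives $S_2\|f\|_{2n/(n-4)}^2\le m$. The one for $f_0$, after a linear change of variables of determinant one, gives
$$S_1\|f\|_{\frac{2n}{n-2}}^2\le3^{1/n}\Big(\|\nabla f_0\|_2^2-\tfrac23\|\partial_1f_0\|_2^2\Big)=3^{1/n}\big(1-\tfrac23\alpha\big).$$
Together with \eqref{Gauss}, these bounds give $\sigma(\Theta/m)^{n/8}\le3^{1/n}\sqrt{\gamma_n}\,(1-\frac23\alpha)$, where
\begin{equation}\label{gamma}
\gamma_n=S_1^{-2}S_2^{1-\frac n4}C_G^{-\frac n4}=\frac{\Gamma(n)}{\Gamma(n/2)}\,\frac{(n+2)(n-4)}{n(n-2)}\,\frac{(1+4/n)^{n^2/8}}{(4(n-2)(n-4))^{n/4}}.
\end{equation}
One finds $\gamma_n\le2.368,\ 2.202,\ 2.059,\ 1.947$ for $n=5,6,7,8$. So $3^{1/n}\sqrt{\gamma_n}\le b_n$, with $b_n$ as in the table below. Since $\Theta\le m$ and $n\le8$, it follows that $\cV(f)/\sigma<\Theta/\sigma\le b_n(1-\frac23\alpha)$. By Lemma \ref{mom},
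\begin{equation}\label{far}
\Big(1+\frac\beta4\Big)\sqrt{1+\frac\beta\alpha}<b_n\big(1-\tfrac23\alpha\big),\qquad\sigma<b_n\big(1-\tfrac23\alpha\big)+\frac{\beta\cL}{4q}.
\end{equation}
The remaining constants in the table are explained next.
$$\begin{array}{c|cccc|l}
n&b_n&\beta_n&h_n&\nu&\text{lower bound for }\Pi\\\hline
5&1.92&1/3&0.304&2.5&3.05+1.05\alpha+2.25\beta-24.75\beta^2\\
6&1.79&1/4&0.246&2.5&3.72-1.07\alpha-1.5\beta-30.4\beta^2\\
7&1.68&1/5&0.195&2.8&2.54-0.25\alpha-2.63\beta-39.3\beta^2\\
8&1.601&1/6&0.161&3&2.03-0.08\alpha-3.86\beta-46.3\beta^2
\end{array}$$

We first show that $\beta<\beta_n$. Otherwise the first inequality in \eqref{far} gives
$$\beta_n<\alpha\big(d(1-\tfrac23\alpha)^2-1\big),\qquad d=b_n^2(1+\beta_n/4)^{-2}.$$
On $[0,1]$ the right side is largest at $\alpha=1-\frac12\sqrt{1+3/d}$, where its value is at most $h_n$. As $h_n<\beta_n$, this is impossible.

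Now take $c=\sigma$ in \eqref{near}, which is allowed since $k\le1$. Use $\sigma^2/t\ge2\nu\sigma-\nu^2t$ for $t=\alpha+\beta$, and the same inequality with $2\nu$ in place of $\nu$ for $t=\sigma-q$. With $\omega=4\nu^2-6\nu>0$, we obtain
$$\frac{\cL}{\delta_n}>\frac{\sigma^2}{\alpha+\beta}+\frac{\sigma^2}{\sigma-q}\ge4\nu^2q-\nu^2(\alpha+\beta)-\omega\sigma.$$
By the second inequality in \eqref{far} and the first in \eqref{Lb}, the quantity
\begin{multline*}
\Pi=4\nu^2(1+\beta)-\nu^2(\alpha+\beta)-\omega b_n\big(1-\tfrac23\alpha\big)\\
-\Big(\frac1{\delta_n}+\frac{\omega\beta_n}{4(1+\beta_n)}\Big)(1+2\alpha+6\beta+9\beta^2)
\end{multline*}
is negative. But \eqref{delta} shows that $\Pi$ is at least the polynomial in the last column. That polynomial is concave and is positive at the four corners of $[0,1]\times[0,\beta_n]$, so it is positive on the whole rectangle. This contradiction completes the proof.
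\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Suppose that $M_{max}<M(Q)$. By Theorem \ref{ThmD} and the value of $C_{GN}$, \eqref{coer} holds with $M_0=M_{max}$ and
$$c=\frac n{n+4}\Big(\Big(\frac{M(Q)}{M_{max}}\Big)^{4/n}-1\Big)>0.$$
This contradicts Proposition \ref{rigid}.
\end{proof}

\begin{remark}\label{fails}
Theorem \ref{ThmD} fails for large $n$. By the phase average, $C_{GN}$ is also the best constant for real functions. So there is a real $f$ with $\|f\|_2=\|\Delta f\|_2=1$ and $\Theta\ge2^{-1/n}$. The Sobolev argument above gives $\Theta^{n/4}\le\gamma_n\|\nabla f\|_2^4$, and $\gamma_n$ is bounded by Stirling's formula. Hence $g_0=\|\nabla f\|_2^2+2\|\partial_1f\|_2^2$ is bounded below independently of $n$. Add to $2^{-1/2}e^{i\eps x_1/8}f$ a wave packet of mass $\frac12$ whose Fourier transform concentrates at $\eps\mathbf e_1$. In the limit the sum has unit mass and
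$$2\Theta\ge2^{-5/n},\qquad2\cV\le1-\tfrac5{128}\eps^2g_0+\tfrac7{16}\eps^4.$$
For a fixed small $\eps$ and large $n$, this gives $\cV<\Theta$.
\end{remark}

\subsection{The orthogonal virial identity in high dimensions}
Write $\xi=(\xi_1,\xi')$, and let $\nabla'$ be the gradient in $x_2,\dots,x_n$.

\begin{lemma}\label{aniso}
If $n\ge5$ and $f\in H^2$, then
$$\|f\|_p^p\le\frac n{n-2}\,S_2^{-1}M(f)^{4/n}\|\nabla'\nabla f\|_2^2.$$
\end{lemma}

\begin{proof}
Rescale $x_1$ in the dual form of the Sobolev inequality. For $0<a\le1$ this gives
$$\int\frac{|\hat h(\xi)|^2\,d\xi}{(|\xi'|^2+a\xi_1^2)^2}\le a^{-2/n}S_2^{-1}\|h\|_{\frac{2n}{n+4}}^2.$$
We integrate in $a$, using $\int_0^1(|\xi'|^2+a\xi_1^2)^{-2}da=|\xi'|^{-2}|\xi|^{-2}$. By duality, $\|f\|_{2n/(n-4)}^2\le\frac n{n-2}S_2^{-1}\|\nabla'\nabla f\|_2^2$. Finally $\|f\|_p^p\le\|f\|_2^{8/n}\|f\|_{2n/(n-4)}^2$ by H\"older's inequality.
\end{proof}

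\begin{proof}[Proof of Theorem \ref{ThmC}]
The formula
$$\log\theta_n=\frac{\log2}2-\frac14\sum_{j\ge1}\frac{4^j+2^{j+1}-1}{j\,n^{j-1}}+2\int_0^1\frac{a\,da}{1+4a/n}$$
shows that $\theta_n$ increases to $\sqrt2e^{-3/4}=0.668\ldots$, and one computes $\theta_9=0.344\ldots$. Stirling's formula gives $\tau\ge\sqrt2(e/2n)^{n/2}$, and hence
\begin{equation}\label{theta}
\theta_n^{4/n}\le\frac{n-2}{n-1}\,S_2C_G.
\end{equation}

Suppose that $M_{max}<\theta_nM(Q)$. Then $M_{max}$ is admissible. Let $u$ be the soliton of Proposition \ref{high}, rotated so that its momentum is parallel to $\mathbf e_1$. Summing \eqref{orth} over $\mathbf e_2,\dots,\mathbf e_n$, we get
$$\frac1T\int_0^T\Big(\|\nabla'\nabla u\|_2^2-\frac{n-1}{n+4}\|u\|_p^p\Big)dt\to0.$$
By \eqref{GN} and \eqref{Gauss}, $M(Q)^{4/n}\le\frac{n+4}{nC_G}$. Lemma \ref{aniso} and \eqref{theta} therefore give
$$\frac{n-1}{n+4}\|u\|_p^p\le\Big(\frac{M_{max}}{\theta_nM(Q)}\Big)^{4/n}\|\nabla'\nabla u\|_2^2.$$
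The factor on the right is less than one, so $\frac1T\int_0^T\|u\|_p^p\,dt\to0$. This contradicts \eqref{param}, since $N\equiv1$.
\end{proof}

\end{document}
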